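# The 2d KPZ equation does not have cube-root fluctuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the KPZ equation on $\mathbb R^2$ at any fixed coupling, with a noise that is white in time and smooth in space. We prove that its fluctuation exponent is strictly smaller than $1/3$, and that the wandering exponent of the associated polymer is strictly smaller than $2/3$. These are the exponents of one space dimension. The proof shows that no local scaling limit with cube-root fluctuations can exist over the plane.

## 1. Introduction

The Kardar–Parisi–Zhang (KPZ) equation
$$\partial_th=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\beta\xi\tag{1.1}$$
describes a randomly growing interface. In one space dimension, with white noise, $h(t,x)$ fluctuates on the scale $t^{1/3}$ and the associated polymer moves on the scale $t^{2/3}$ [BQS11, ACQ11].

Dimension two is critical. Caravenna, Sun and Zygouras constructed the critical $2d$ Stochastic Heat Flow (SHF) [CSZ23a]. They then showed that it is not a Gaussian Multiplicative Chaos [CSZ23b], and read this as evidence that the $2d$ KPZ solution is not Gaussian. In the critical window this has now been confirmed [B+26].

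For a noise of range one and small $\beta$, the critical window describes times of order $e^{4\pi/\beta^2}$. The main question is what happens afterwards. Simulations indicate a new universality class, with fluctuations near $t^{0.24}$ [PP15]. In this paper we prove that the exponents are indeed strictly smaller than in dimension one.

### 1.1. Reminder: the mollified equation

Let $\xi$ be space-time white noise convolved in space with a smooth, radial, compactly supported probability density $\varphi$ on $\mathbb R^2$. Let $u$ be the Itô solution of $\partial_tu=\frac12\Delta u+\beta u\xi$ with $u(0,\cdot)=1$. Then $h=\log u$ solves (1.1) up to a constant drift. By the Feynman–Kac formula, $h(t,x)$ has the law of
$$\log\mathbf E\Big[e^{\beta\int_0^t\xi(s,B_s)\,ds}\Big]-\tfrac12\beta^2\|\varphi\|_2^2\,t,$$
where $B$ is a planar Brownian motion started at $0$. We write $\langle\cdot\rangle_t$ for the polymer measure, which weights $B$ by this exponential.

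### 1.2. Main result I: the exponents

**Theorem 1.1.** *For every $\beta>0$ there are $\lambda_*\in\mathbb R$, $\delta>0$ and $C<\infty$ such that, for all $t\ge1$,*
$$\mathbb E\exp\Big(\frac{|h(t,x)-\lambda_*t|}{Ct^{1/3-\delta}}\Big)\le2,\qquad \mathbb E\langle|B_t|^2\rangle_t\le Ct^{4/3-\delta}.$$

In particular $\operatorname{Var}h(t,x)\le Ct^{2/3-2\delta}$. We do not assume that exponents exist.

### 1.3. Main result II: no cube-root landscape over the plane

Definition 3.1 introduces *landscapes*. These are local, shear-invariant random directed metrics over $\mathbb R^2$, analogous to the directed landscape of [DOV22]. A landscape has fluctuations of size $r_k$ on time scales $\tau_k\downarrow0$.

**Theorem 1.2.** *Every landscape satisfies $\sup_kr_k^3/\tau_k=\infty$.*

If Theorem 1.1 failed, a suitable scaling limit would contradict Theorem 1.2.

The idea behind Theorem 1.2 is as follows. We consider geodesics from two points to a common endpoint, and the response of their competition to a shear of the environment. This response is a vector. It splits into contributions of short time slabs, and their total variation $T_k$ increases as the slabs shrink.

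A slab contributes only if the two geodesics come close in it. This happens a bounded number of times at each scale, so $T_k\lesssim(r_k^3/\tau_k)^{1/2}$ at good scales. On the other hand, in the plane the geodesics can turn around each other before they merge. The contributions then point in different directions, and $T_k$ grows at every good scale. This turning is what fails on the line.

### 1.4. Background

Gaussian concentration gives $\operatorname{Var}h\le Ct$. For lattice models the hypercontractive method gains a logarithm [BKS03, AZ13]. For Gaussian polymers, Mejane bounded the wandering exponent by $3/4$ [Mej04]. Multiscale improvements of the variance bound for rotationally invariant first-passage percolation are given in [BSS26, AB26]. The free energy beyond the critical window is studied in [BCT25, BN26]. We know of no earlier result placing the $2d$ exponents strictly below the $1d$ ones.

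We borrow several ideas.

- Gaussian convexity is due to Ehrhard, Auffinger and Chen [Ehr83, AC15, Che26]. Liu and Xie applied it to polymers and the SHF [LX26].
- Lemma 2.1 combines fractional moment coarse-graining [CV06] with Alexander's approach to nonrandom fluctuations [Ale97].
- Shear invariance is central in [BCK14, DEHP24].
- Planting favourable regions goes back to van den Berg and Kesten [vdBK93].
- In dimension one, height covariances are related to coalescence in [GQX26].

The loss of a direction across scales is also reminiscent of the Mermin–Wagner theorem.

### 1.5. Future perspectives

Our $\delta$ comes from a compactness argument and is not explicit. The estimates are not uniform in the range of the noise, so we do not obtain the long-time statement for the SHF itself. We do not address the existence or the value of the exponents.

### 1.6. Organization of the paper

- In Section 2 we define the scales of the polymer.
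- In Section 3 we introduce landscapes and deduce Theorem 1.1 from Theorem 1.2.
- In Section 4 we reduce Theorem 1.2 to two propositions.
- In Sections 5 and 6 we prove these propositions.

Throughout, $A$ is a large absolute constant and $D(\rho)$ is the disc of radius $\rho$ about $0$. The constants $c,C$ may change from line to line.

## 2. Scales of the polymer

Let $g_t$ be the heat kernel. Using the Brownian bridge from $(s,x)$ to $(t,y)$, set
$$S_{s,t}(x,y)=\log\mathbf E^{x\to y}\Big[e^{\beta\int_s^t\xi(u,B_u)du}\Big]-\lambda(t-s),\qquad Z_{s,t}(x,y)=g_{t-s}(y-x)e^{S_{s,t}(x,y)}.$$
Write $S_t=S_{0,t}$ and $Y_t=\log\int Z_{0,t}(0,y)\,dy$. The joint law of $S$ is invariant under the *shears*
$$S_{s,t}(x,y)\mapsto S_{s,t}(x+a+ws,\;y+a+wt).\tag{2.1}$$
In particular the law of $S_t(x,y)$ does not depend on $(x,y)$, and we often omit these arguments.

By Jensen's inequality, $\mathbb EY_t$ and $\log\mathbb Ee^{mY_t}$, for $0<m\le1$, are superadditive. Choose $\lambda$ so that $\mathbb EY_t/t\to0$, and let $\Lambda(m)=\lim t^{-1}\log\mathbb Ee^{mY_t}$. Then
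$$\mathbb ES_t\le\mathbb EY_t\le0,\qquad\mathbb Ee^{mS_t}\le\mathbb Ee^{mY_t}\le e^{\Lambda(m)t}.\tag{2.2}$$

We use two facts about a convex Lipschitz function $F$ of a Gaussian vector. They extend to $S_t$ and $Y_t$ by approximation.

- **[Ehr83]** The function $x\mapsto\mathsf N^{-1}(\mathbb P(F\le x))$ is concave, where $\mathsf N$ is the normal distribution function. In particular, the median of $F$ is at most its mean.
- **[Che26]** The function $m\mapsto m^{-1}\log\mathbb Ee^{mF}$, equal to $\mathbb EF$ at $0$, is convex on $\mathbb R$.

Gaussian concentration gives $0\le\Lambda(m)\le Cm^2$. Hence $\Lambda(m)/m^2$ is nondecreasing. The same is true with $\bar\Lambda(m)=\max(\Lambda(m),m^4)$ in place of $\Lambda$.

### 2.1. The scales

Set $r_k=2A^k$, $L_0=1$, $m_0=\frac12$ and $\tau_0=1/\bar\Lambda(m_0)$. For $k\ge1$ choose $m_k\le m_{k-1}$, $L_k\ge1$ and $\tau_k$ with
$$L_k=m_kr_k=\tau_k\bar\Lambda(m_k)=1+\log(\tau_k/\tau_{k-1}).\tag{2.3}$$
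This is possible because $e^{L-1}\tau_{k-1}\bar\Lambda(L/r_k)/L$ is below $1$ at $L=1$ and at least $1$ at $L=AL_{k-1}$.

Monotonicity of $\bar\Lambda(m)/m^2$ gives $L_ke^{L_k-1}\ge A^2$, so $\tau_k/\tau_{k-1}\ge A^{3/2}$. Also $\tau_k\le r_k^4$. Put $\ell_k=(r_k\tau_k)^{1/2}$.

**Lemma 2.1.** *There is $C_0$ such that, for $k,n\ge1$, $T\le n\tau_k$ and discs $D,D'$ of radius $\ell_k$,*
$$\mathbb E\exp\Big(m_k\sup_{D\times D'}|S_T|\Big)\le e^{C_0nL_k}.\tag{2.4}$$
*If moreover $T\ge\tau_k$, then $\mathbb Ee^{m_kS_T}\ge\exp\big(\Lambda(m_k)T-C_0(L_k+\log n)\big)$.*

*Proof.* For bounded $T$, Jensen's inequality gives all exponential moments of $S_T$ and $\nabla S_T$. By Morrey's inequality, (2.4) holds for $k=0$ and $n\le4$ if $C_0$ is large.

We argue by induction. We drop the index $k$ and use primes for level $k-1$. Within this proof $C$ is absolute. Note that $mr'=L/A$, and that $D\times D'$ is covered by $e^{CL}$ pairs of discs of radius $\ell'$.

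It suffices to bound the exponential moment on one such pair, centred at $0$, by
$$\exp\big(C(nL+C_0L/A)\big).$$
Indeed, the induction then closes when $A,C_0\ge2C$. For $T\le4\tau'$ this bound follows from the induction hypothesis and Jensen's inequality.

*Upper bound.* Let
$$R=\sup_{|x|\le5\ell',\,z}\big(|S_{\tau'}(x,z)|-r'|z|/\ell'\big),\qquad\kappa(z)=g_{\tau'}(z)e^{2r'|z|/\ell'}.$$
By induction, $\mathbb Ee^{m'R}\le e^{CC_0L'}$. For $|x|\le\ell'$ and all $z$,
$$Z_{0,\tau'}(x,z)\le e^R\kappa(z),\qquad\kappa(z)\le e^{R+13r'}\sum_{x'\in\{\pm5\ell'e_1,\pm5\ell'e_2\}}Z_{0,\tau'}(x',z).$$
Apply this at both ends of $[0,T]$, where $T>2\tau'$. The two copies of $R$ are independent of each other and of the middle piece. Each is at most $CC_0r'$ with probability at least $\frac12$. Therefore, for $\tilde m\le m$,
$$\mathbb E\sup_{|x|,|y|\le\ell'}e^{\tilde mS_T(x,y)}\le Ce^{CC_0L/A}\,\mathbb Ee^{\tilde mS_T}.\tag{2.5}$$
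By (2.2) and (2.3), $\mathbb Ee^{mS_T}\le e^{nL}$. This proves the upper bound.

*Lower bound at a point.* Decompose $Z_{0,NT}$ according to the squares of side $\ell'$ visited at times $T,2T,\dots$. Use subadditivity of $x\mapsto x^{\tilde m}$ and let $N\to\infty$. For $\tilde m\in\{m/2,m\}$ this gives
$$e^{\Lambda(\tilde m)T}\le C\Big(1+\frac T{\tilde m\ell'^2}\Big)\,\mathbb E\sup_{|x|,|y|\le\ell'}e^{\tilde mS_T(x,y)}.$$
The prefactor is at most $ne^{CL}$. With (2.5), this proves the second assertion of the lemma, and also its analogue for $m/2$.

For $\psi(m)=m^{-1}\log\mathbb Ee^{mS_T}$, convexity gives $\psi(-m)\ge4\psi(m/2)-3\psi(m)$. Hence $\mathbb Ee^{-mS_T}$ obeys the required bound.

*Uniform lower bound.* For $T>4\tau'$, restrict the path to $D(\ell')$ at times $\tau'$ and $T-\tau'$. By Jensen's inequality, for $|x|,|y|\le\ell'$,
$$S_T(x,y)\ge\overline S-R_1-R_2-Cr'.$$
Here $\overline S$ is the average of $S_{\tau',T-\tau'}$ over $D(\ell')^2$, and $R_1,R_2$ are the suprema of $|S|$ over $D(\ell')^2$ on the two end pieces. These three variables are independent, and the bound follows. ∎

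Let $t_k$ be the power of two in $(\tau_k/2,\tau_k]$.

**Lemma 2.2.** *If $k$ is large and $\Lambda(m_k)\ge m_k^4$, there is $T\in t_k\mathbb N$ with $T\le C\tau_k$ such that*
$$\mathbb P(S_T\ge sr_k)\ge e^{-Cs^2L_k}\qquad\text{for all }s\ge1.$$

*Proof.* Drop the index $k$. We fix a large $G$ and then a large $n$. Let $T_0=n\tau$ and $\theta=(r/T_0)^{1/2}$. Let $\sigma$ be the first time at which the continuous process $\log\int Z_{0,t}(0,y)e^{\theta|y|}dy$ reaches $Gr$.

Restart at $\sigma$ and apply (2.4) with a union bound over discs. Together with the second part of Lemma 2.1, this gives
$$e^{(n-C_0-C_0\log n)L}\le\mathbb Ee^{mY_{T_0}}\le e^{GL}+\mathbb P(\sigma\le T_0)\,e^{(G+C_n)L}.$$
So $\mathbb P(\sigma\le T_0)\ge e^{-CL}$.

On this event, some square of side $\ell$ with centre $y\in\ell\mathbb Z^2$ carries mass at least $e^{(G-C)r-2\theta|y|}$ at time $\sigma$. Continue to $y$ at the time $T\in t_k\mathbb N\cap(\sigma+t_k,\sigma+2t_k]$. By (2.4), with conditional probability at least $\frac12$,
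$$S_T(0,y)\ge(G-C)r+|y|^2/(8T_0).$$
Here $C$ does not depend on $n$ or $G$, and we take $G=C+2$. Thus
$$\sum_{T,y}\mathbb P\big(S_T>r+|y|^2/(8T_0)\big)\ge e^{-CL}.$$
Each term is at most $\mathbb P(S_T>r)^{1/2}e^{CL-m|y|^2/(16T_0)}$. Hence $\mathbb P(S_T>r)\ge e^{-CL}$ for some $T$.

The concave function $x\mapsto\mathsf N^{-1}(\mathbb P(S_T\le xr))$ is nonnegative at $0$, by (2.2). It is at most $C\sqrt L$ at $1$, and hence at most $Cs\sqrt L$ at $s$. ∎

### 2.2. Transversal fluctuations

Fix $k$ and $n$, and an interval $[0,T]$ with $T\le n\tau_k$. Define
$$\mathcal K^\pm=C_n\vee\sup\Big\{\pm S_{s,t}(x,y)/r_k-10q-10\log\big(2+|x|/\ell_k+|y|/\ell_k\big)\Big\}.$$
The supremum is over $q\ge0$, over $s<t$ in $2^{-q}T\mathbb Z\cap[0,T]$, and over all $x,y$. Put $\mathcal K=\mathcal K^++\mathcal K^-$. By (2.4) and a union bound,
$$\mathbb P(\mathcal K^\pm\ge C+u)\le e^{-uL_k}.\tag{2.6}$$

**Lemma 2.3.** *The contribution to $Z_{0,T}(x,y)$ of the paths that deviate by at least $\rho$ from the straight line is at most*
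$$g_T(y-x)\exp\Big(-c\rho^2/T+Cr_k\big(\mathcal K^++\log(2+|x|/\ell_k+|y|/\ell_k)\big)\Big),$$
*with absolute constants $c,C$.*

*Proof.* We may assume $\rho^2\ge C r_kT$. In Lévy's construction, such a path has a midpoint displacement of some generation $q$ exceeding $2^{-q/4}\rho/8$.

Cut $Z$ at the three times involved, and bound the four factors $e^S$ using $\mathcal K^+$. A small part of the Gaussian weight absorbs the logarithms of the intermediate positions. The rest contributes $\exp(-c\rho^22^{q/2}/T)$. Now sum over the $2^q$ intervals and over $q$. ∎

## 3. Landscapes

### 3.1. Definition and reduction

Consider random continuous functions
$$\mathcal L_{s,t}(x,y)=S_{s,t}(x,y)-\frac{|x-y|^2}{2(t-s)},$$
indexed by dyadic $0\le s<t\le1$. The *length* $\operatorname{len}\gamma$ of a continuous path is the infimum, over dyadic partitions, of $\sum_i\mathcal L_{t_i,t_{i+1}}(\gamma(t_i),\gamma(t_{i+1}))$.

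**Definition 3.1.** Let $r_k=A^{-k}$. Let $\tau_k$ be powers of two with $\tau_0=1$, let $L_k\ge1$, and put $\ell_k=(r_k\tau_k)^{1/2}$. We call $\mathcal L$ a *landscape* if the following hold.

- **(L1)** $\mathcal L_{s,u}(x,z)=\max_y\big(\mathcal L_{s,t}(x,y)+\mathcal L_{t,u}(y,z)\big)$. Disjoint time intervals are independent. The law is invariant under dyadic time shifts, rotations and the shears (2.1).
- **(L2)** The values of $S$ are positively associated. The lengths of paths with graphs in disjoint relatively open subsets of $[s,t]\times\mathbb R^2$ form independent families.
- **(L3)** If $t-s\le n\tau_k$, then $\mathbb P\big(\sup_{D(\ell_k)^2}|S_{s,t}|\ge(Cn+u)r_k\big)\le e^{-uL_k}$.
- **(L4)** There is a dyadic $\theta_k\le\tau_k/2$ with $\mathbb P(S_{0,\theta_k}(0,0)\ge sr_k)\ge e^{-Cs^2L_k}$ for all $s\ge1$.
- **(L5)** We have $\tau_k/\tau_{k+j}\ge\frac12A^{3j/2}$, $\tau_k/\tau_{k+1}\le e^{L_k}$ and $\sum_{k<n}L_k\le Cn$. For every $\varepsilon>0$ there is $L_*$ with $\limsup_n\frac1n\sum_{k<n}(L_k-L_*)_+\le\varepsilon$.

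Here larger $k$ means a *finer* scale. Probability spaces are completed, so that suprema over Borel families of paths are measurable.

For the polymer scales of Section 2, let $b_n=\inf_k\log(\tau_{k+n}/\tau_k)$. This sequence is superadditive. Let $\mu=\lim b_n/n=\sup b_n/n$.

**Proposition 3.2.** *If $\mu\le3\log A$, there is a landscape with $\sup_kr_k^3/\tau_k<\infty$.*

*Proof.* **Choice of scales.** Let $e_N=\max_{j\le N}(\mu j-b_j)=o(N)$. Choose $k=k_N$ with $\log(\tau_{k+N}/\tau_k)\le\mu N+1$. Then
$$|\log(\tau_{k+j}/\tau_k)-\mu j|\le e_N+1\qquad\text{for }j\le N.$$
Put $\varepsilon_N=4(e_N+1)/N$. Let $j\le N$ minimise $\log\tau_{k+j}-(\mu+\varepsilon_N)j$, and set $K=k+j$. Then $j\ge3N/4$ and
$$\log(\tau_K/\tau_{K-i})\le(\mu+\varepsilon_N)i\qquad\text{for }i\le j.\tag{3.1}$$

For fixed $i$, the numbers $L_{K-i}$ are therefore bounded as $N\to\infty$. Since $\tau_k\le r_k^4$, we also have $\tau_{K-i}/r_{K-i}^4\to0$. If $\Lambda(m_{K-i})<m_{K-i}^4$, this ratio would equal $L_{K-i}^{-3}$. So Lemma 2.2 applies at level $K-i$ for large $N$.

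**The limit.** Fix a power of two $n_0$ such that $n_0t_k\ge2T$ in Lemma 2.2. Measure time in units $n_0t_K$, measure $S$ in units $r_K$, and measure space in units $(n_0t_Kr_K)^{1/2}$. Level $K-i$ becomes level $i$. Along a subsequence, all the rescaled parameters converge.

Each $S_{s,t}$ is equicontinuous in probability. To see this, split off an initial piece of duration $\tau_i$.

- By Lemma 2.3, its endpoint can be restricted to a bounded set.
- On that set, $|S|\le Cr_i(1+i)$ with high probability, by (2.4) and (3.1).
- Moving the starting point by $\varepsilon$ changes the quadratic term by at most $C\varepsilon/\tau_i$.

Let $\varepsilon\to0$ and then $i\to\infty$, and argue in the same way at the other end. We can thus extract a joint limit in law.

Laplace's method gives (L1), since $\log\tau_K=o(r_K)$. Lemmas 2.1 and 2.2 give (L3) and (L4). The values of $S$ are increasing functions of the noise, so they are associated [Pit82], and this passes to the limit.

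**Locality.** Take disjoint compact sets at mutual distance at least $4\rho$. Lengths of paths in these sets are determined, for any $q$, by the values $\mathcal L_{t,t+2^{-q'}}(x,y)$ with $q'\ge q$, with $(t,x)$ in the set, and with $|x-y|\le\rho$.

Restrict the corresponding partition functions to paths within $\rho$ of the straight line. For large $q$ and $N$, the restricted families are independent. By Lemma 2.3 and (2.6), the restriction changes each partition function by a factor at most $2$, except with total probability $\sum_{q'\ge q}C2^{q'}e^{-c\rho^22^{q'}}$. Let $N\to\infty$ and then $q\to\infty$ to obtain (L2).

**The scales of the limit.** By (3.1), $\sum_{i<n}(L_i-1)\le\mu n$ and $\tau_i\ge ce^{-\mu i}\ge cr_i^3$. Every block of $n$ consecutive levels satisfies $\sum(L_i-1)\ge b_n$. Cutting into such blocks shows that the averages of $(L_i-1-b_n)_+$ have upper limit at most $\mu-b_n/n$. This proves (L5). ∎

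**Proof of Theorem 1.1.** By Theorem 1.2 and Proposition 3.2, $\mu>3\log A$. Hence $r_k\le C\tau_k^{1/3-\delta}$ for some $\delta>0$.

For $\tau_{k-1}<t\le\tau_k$ we get $r_k=Ar_{k-1}\le Ct^{1/3-\delta}$. We also have
$$|Y_t|\le Cr_k+\sup_y\big(|S_t(0,y)|-r_k|y|/\ell_k\big).$$
So (2.4) gives $\mathbb Ee^{|Y_t|/r_k}\le C$, which is the first bound.

By shear invariance, $Y_t+\log\langle e^{w\cdot B_t}\rangle_t-|w|^2t/2$ has the law of $Y_t$. Take $w=\pm\theta e_1,\pm\theta e_2$ with $\theta^2=r_k/t$. Then $\log\langle e^{\theta|B_t|/2}\rangle_t$ has $L^2$ norm at most $Cr_k$. By Jensen's inequality, $\mathbb E\langle|B_t|^2\rangle_t\le Cr_k^2/\theta^2=Cr_kt$. ∎

### 3.2. Basic properties

From now on $\mathcal L$ is a landscape. In the *units of level $k$* we have $r_k=\tau_k=\ell_k=1$. The unit of velocity is $v_k=\ell_k/\tau_k$. Working in the *frame* of a space-time line, called its *axis*, means applying the shear that sends this line to $x=0$. This changes lengths only by endpoint terms.

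Define $\mathcal K^\pm$ as before, so that (2.6) holds. The proof of Lemma 2.3, with maxima in place of integrals, gives the following. In the units of level $k$, a path from $x$ to $y$ of bounded duration $T$ satisfies
$$\operatorname{len}\gamma\le-\frac{|x-y|^2}{2T}-\frac{c\,\operatorname{dev}(\gamma)^2}T+C\big(\mathcal K^++\log(2+|x|+|y|)\big).\tag{3.2}$$
Here $\operatorname{dev}$ is the maximal distance from the straight line, and $c,C$ are absolute.

Choosing maximising midpoints produces geodesics. Their midpoint displacements of generation $q$ are $O((2^{-q}(\mathcal K+q))^{1/2})$ on bounded sets. So geodesics are $\frac14$-Hölder, with a constant that has all moments.

**Shears.** Let $f$ be a real piecewise linear function with dyadic breakpoints, and let $u\in\mathbb R^2$. Put $V_f(\gamma)=\int f'\,d\gamma$ and
$$\operatorname{len}^{uf}(\gamma)=\operatorname{len}(\gamma+uf)+u\cdot V_f(\gamma)+\tfrac12|u|^2\|f'\|_2^2.$$
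By (L1), $\operatorname{len}^{uf}$ has the same law as $\operatorname{len}$. We write $\mathcal L^{uf}$ and $S^{uf}$ for the corresponding objects.

**Good levels.** We will fix two small numbers $\delta_1,\delta_2$ in Section 5. By (L5) and the Hardy–Littlewood maximal inequality, there are constants $L_*(\delta_1),L_*(\delta_2)$ and infinitely many $k$ such that
$$\sum_{|i|\le n,\;k+i\ge0}\big(L_{k+i}-L_*(\delta)\big)_+\le\delta n\qquad\text{for all }n\ge1\text{ and }\delta\in\{\delta_1,\delta_2\}.\tag{3.3}$$
We call these levels *good*.

A level $k$ is *tempered* if $L_{k+i}\le C(1+i)$ for all $i\ge0$. Level $0$, the good levels and their successors are tempered with a common constant. In the units of a tempered level, (L3) gives, for $t-s\le\tau_{k+i}$ and $\varepsilon\le1$,
$$\mathbb P\big(\exists x,y:\ |S_{s,t}(x,y)|>\varepsilon(1+|x|+|y|)\big)\le Ce^{-c\varepsilon A^i+Ci^2}.\tag{3.4}$$
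As in Proposition 3.2, it follows that $S_{s,t}$ is equicontinuous in probability on bounded sets. This is uniform over tempered levels, for $t-s$ in a compact subset of $(0,\infty)$.

**Lemma 3.3 (Spikes).** *Use the units of level $k$. Fix $M,J\ge1$ and $j\ge j(M,J)$. There is a constant $C_j=C(M,J,j)\ge A^j$ with the following property. Put $p=e^{-C_jL_{k+j}}$.*

*For every point $(t,z)$ there are a closed tube $[t,t+\theta_{k+j}]\times(z+D(\rho))$ with $\rho<\ell_{k+J}$, and two events $\mathcal H,\mathcal D$, such that:*

1. *$\mathcal H$ is determined inside the tube and $\mathbb P(\mathcal H)\ge p$. On $\mathcal H$, some path in the tube from $z$ to $z$ has length at least $M$.*
2. *$\mathcal D$ is decreasing, is determined by this time interval, and $\mathbb P(\mathcal D^c)\le p^3$. On $\mathcal D$, every path on this interval that meets the tube has length at most $CM^2A^j$. If it also leaves $z+D(\ell_{k+J})$, its length is at most $-M(1+\sup|\gamma-z|^2)$.*

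*Proof.* Apply (L4) at level $k+j$ with $s=MA^j$. Let $\mathcal D=\{\mathcal K^+\le C's^2\}$ at that level, centred at $z$, with $C'$ large.

By (3.2), on $\mathcal D$ a path of nonnegative length from $z$ to $z$ stays strictly within $\rho=Cs\ell_{k+j}$ of $z$. This gives (1).

On $\mathcal D$, a path that meets the tube and reaches distance $R$ from $z$ has length at most $Cs^2r_{k+j}-cR^2/\tau_{k+j}$. By (L5), $\ell_{k+J}/\ell_{k+j}\ge\frac12A^{5(j-J)/4}$, which is much larger than $s$ when $j$ is large. This gives (2) and $\rho<\ell_{k+J}$. ∎

## 4. Proof of Theorem 1.2: the variation of a shear response

Suppose that
$$r_kv_k=(r_k^3/\tau_k)^{1/2}\le C\qquad\text{for all }k.\tag{4.1}$$
We first show that two geodesics respond to a shear.

**Proposition 4.1.** *Use the units of a tempered level. There are $\kappa,\theta>0$, uniform over such levels, with the following property.*

*There are a vector $x$ with $\kappa\le|x|\le1$, whose direction can be prescribed, and a piecewise linear $f$ with $0\le f\le1$, $|f'|\le1/\theta$ and support in $[\theta,1-\theta]$, such that for $u=-\theta^2x/|x|$,*
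$$\mathbb E\max\big(S^{uf}_{0,1}(x,0),S_{0,1}(0,0)\big)\le\mathbb E\max\big(S_{0,1}(x,0),S_{0,1}(0,0)\big)-\kappa|u|-\tfrac12|u|^2\|f'\|_2^2.\tag{4.2}$$

*Proof.* Let $\Theta(x)=\mathbb E\max(S_{0,1}(x,0),S_{0,1}(0,0))$, and let $e$ be a unit vector. Place a high spike at $(0,e)$.

With probability at least $\frac12$, the paths from $0$ that avoid the tube have length at most $C$, and the landscape after the spike has $\mathcal K\le C$. These events are independent of $\mathcal H$. On their intersection with $\mathcal H\cap\mathcal D$ we have $S_{0,1}(e,0)\ge S_{0,1}(0,0)+1$. Hence $\Theta(e)-\Theta(0)\ge\kappa_0>0$.

By equicontinuity, $\Theta(\eta e)\le\Theta(0)+\kappa_0/2$ for a small dyadic $\eta$. So for every small dyadic $\theta$ there is $x$ on the segment $[\eta e,e]$ with $\Theta(x+u)\le\Theta(x)-\kappa_0|u|/2$.

For $f^0(t)=1-t$ we have $S^{uf^0}_{0,1}(x,0)=S_{0,1}(x+u,0)$. Let $f$ equal $f^0$ on $[2\theta,1-2\theta]$, vanish outside $[\theta,1-\theta]$, and be linear in between. We bound the effect of the two changes on the expected maximum.

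*Near time $0$.* Restrict both paths to stay within $\eta/4$ of their starting points during $[0,2\theta]$. By (L2), the joint law of the two restricted values does not depend on the shear during this interval. By (3.2), the restriction affects a geodesic only with probability smaller than any power of $\theta$. Insert a floor $-1/\theta$ in the maxima to control that event. The total error is $o(\theta^2)$.

*Near time $1$.* The change in $V_f(\gamma)$ is at most $C\sup_{t\ge1-2\theta}|\gamma(t)|$. By the Hölder bound on geodesics, the error is $O(|u|\theta^{1/4})$.

Finally $|u|^2\|f'\|_2^2=O(\theta^3)$. All these errors are $o(|u|)$, which proves (4.2). ∎

### 4.1. Two colours

Take $x$ and $f_0=f$ from Proposition 4.1 at level $0$. We consider paths from $(0,\pm x/2)$ to $(1,0)$. For a parameter $\zeta\in\mathbb R$, the *weight* of a path is its length, plus $\zeta$ if it starts from $-x/2$. Define
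$$h^a_t=\mathcal L_{0,t}(x/2,\cdot),\quad h^b_t=\mathcal L_{0,t}(-x/2,\cdot)+\zeta,\quad h_t=h_t^a\vee h_t^b,\quad h_t^+=\mathcal L_{t,1}(\cdot,0).$$
Let $F^\sigma=h_1^\sigma(0)$ for $\sigma\in\{a,b\}$, and $F=F^a\vee F^b$. Note that $F^a-F^b+\zeta$ does not depend on $\zeta$.

A point $(t,y)$ has *colour* $a$ if $h^a_t(y)>h_t^b(y)$, and colour $b$ otherwise. Every point is reached by an optimal path that has its colour at all earlier times. So the best weight $G_t^\sigma$ of a path with colour $\sigma$ at time $t$ is nonincreasing in $t$. Also $G_t^\sigma\le F^\sigma$.

Fix a geodesic $\gamma^a$ for $F^a$. Let $f$ be supported in $[t,1)$, and let $G^{a,u}_t$ be $G^a_t$ computed with $\operatorname{len}^{uf}$. Using the path $\gamma^a-uf$, we get
$$\max(G_t^{a,u},G_t^b)\ge F+\mathbf 1_{\{F^a>F^b\}}\,u\cdot V_f(\gamma^a)-\tfrac12|u|^2\|f'\|_2^2.\tag{4.3}$$
The same inequality holds with $\mathcal L_{0,1}^{uf}(x/2,0)$ and $F^b$ on the left.

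A *slab* of level $k$ is an interval $B=[t_B-2\tau_k,t_B+2\tau_k]$ with $t_B\in\tau_k\mathbb Z$. We only use slabs with $t_B\in[\theta,1-\theta]$, where $\theta$ belongs to $f_0$, and levels $k\ge k_0$, where $\tau_{k_0}\ll\theta$. Let $f_B(t)=(1-|t-t_B|/\tau_k)_+$, and set
$$\Omega_B=\mathbb E_B\big[\mathbf 1_{\{F^a>F^b\}}V_{f_B}(\gamma^a)\big],\qquad T_k=\sum_Bf_0(t_B)\int\mathbb E|\Omega_B|\,d\zeta.$$
Here $\mathbb E_B$ denotes conditional expectation given the landscape outside $B$.

For the slabs $B'$ of any finer level, $f_B=\sum_{B'}f_B(t_{B'})f_{B'}$. Every $B'$ that occurs in this sum is contained in $B$. Therefore
$$\Omega_B=\sum_{B'}f_B(t_{B'})\,\mathbb E_B\Omega_{B'},\tag{4.4}$$
and $T_k$ is nondecreasing.

By (4.2), (4.3) and shear invariance, $\mathbb E[\mathbf 1_{\{F^a>F^b\}}V_{f_0}(\gamma^a)]$ is bounded away from zero for small $|\zeta|$. Hence $T_k\ge c_0>0$.

**Proposition 4.2.** *At all large good levels, $T_k\le Cr_kv_k$.*

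**Proposition 4.3.** *There is $c>0$ such that every large good level $k$ has some $k'>k$ with $T_{k'}\ge T_k+c$.*

By (4.1) and Proposition 4.2, the sequence $T_k$ is bounded. By Proposition 4.3 it is unbounded. This contradiction proves Theorem 1.2.

## 5. Proof of Proposition 4.2: upper bound via counting encounters

### 5.1. Encounters

Let $I\subset(0,1)$ be an interval of the grid $\tau_k\mathbb Z$. In the units of level $k$, write it as $[0,1]$. Fix a small absolute constant $b_0>0$.

The *encounter* event $\mathcal A_I(K)$ holds if there are a frame, numbers $\alpha,\alpha^+$ and a time $s\in[-K,0]$ such that:

- **(a)** $h_0(x)\le\alpha+K+b_0|x|^2$ and $h_1^+(x)\le\alpha^++K+b_0|x|^2$ for all $x$.
- **(b)** For each colour, a path with that colour at time $s$ reaches $D(K)$ at time $0$ with weight at least $\alpha$. Also, $h_1^+\ge\alpha^+$ somewhere in $D(K)$.
- **(c)** $F\le\alpha+\alpha^++K$.

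Let $N_k(K)=\sum_I\int\mathbb P(\mathcal A_I(K))\,d\zeta$. Define $N_k(K,\delta)$ in the same way, with the extra requirement that $|h_0^a-h_0^b|\le\delta$ on $D(1/\delta)$.

**Lemma 5.1.** *We have $N_k(K)\le C_Kr_k/\tau_k$. Moreover, there is $K_0$ such that for every $K$ and $J\ge J(K)$,*
$$N_k(K)\le r_k\,e^{C_{K,J}L_{k+j_2}}+e^{C_KL_{k+j_1}}\,\frac{\tau_{k+J}}{\tau_k}\,N_{k+J}(K_0),\tag{5.1}$$
*where $j_1=j_1(K)$ and $j_2=j_2(K,J)$. For $\delta\le\delta(K)$, the same bound holds for $N_k(K,\delta)$ with the first term multiplied by $\delta$.*

*Proof.* **Step 1: conditioning.** Condition on the landscape outside $I$. Among the frames satisfying (a) and (b), and the extra requirement if there is one, choose one with $\alpha+\alpha^+$ within $1$ of the supremum. Normalise $\alpha=\alpha^+=0$.

Let $\mathcal F$ be the event that every path avoiding the cylinder $I\times D(\rho)$ has weight at most $K+1$. Then $\mathcal A_I(K)\subset\mathcal F$. We work under $\mathbb Q=\mathbb P(\cdot\mid\mathcal F)$.

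Upper bounds on $S$ are at least as likely under $\mathbb Q$ as under $\mathbb P$, by association. This remains true conditionally on the landscape outside a time interval.

Lower bounds will be needed only for endpoints in a disc $D(\rho_0)$. For these, restrict the paths to the open cylinder. The restricted values are smaller, and they are independent of $\mathcal F$. If $\rho$ is large, they equal the true values with $\mathbb P$-probability close to one, by (3.2). This holds simultaneously for boundedly many time intervals, and for all grid intervals of length $O(\tau_{k+J})$.

Call the configuration *regular* if $\mathcal K^+\le C$, and $S\ge-C_K$ on $D(\rho_0)^2$, on each of the boundedly many intervals cut out by the times under consideration. This has $\mathbb Q$-probability at least $0.99$. By (a), (b) and (3.2), with $b_0$ small, regularity implies:

- $F\le C_K$, and $h_t(x),h_t^+(x)\le C_K(1+|x|^2)$ at the times $t\in[\frac14,\frac34]$ considered;
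- at such a time, paths of either colour at time $s$ reach every point of $D(\rho_0)$ with weight at least $-C_K$;
- optimal paths to $D(1)$ at time $\frac34$ stay in a disc $D(\rho_1)$ during $[0,\frac34]$.

The radius $\rho_1=\rho_1(K)$ needs only the lower bound on $D(K+1)$. We choose it first, then $\rho_0=\rho_1+K+2$, and then $\rho$.

Regularity also gives $|F^a-F^b|\le C_K$. Integrating over $\zeta$ and summing over $I$ proves the first assertion.

**Step 2: steering.** Let $t\in[\frac14,\frac34]$ and $C_1\ge0$. Let an event $E$ and a point $z\in D(\rho_1)$ be determined before time $t$. Place a spike at $(t,z)$, with radius parameter $J$ and height $M$ large in terms of $K$ and $C_1$.

On the interval of the spike, impose the upper bound (3.2) only on paths avoiding the tube. Then $\mathcal F$, $E$ and regularity are jointly independent of $\mathcal H$. So these events hold, together with $\mathcal H\cap\mathcal D$, with $\mathbb Q$-probability at least $\mathbb P(\mathcal H)(\mathbb Q(E)-0.1)$.

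In that case $F\ge M-C_K$. Paths that avoid the tube have weight at most $C_K$. So do paths that meet it and leave $z+D(\ell_{k+J})$ during the spike. Hence every path of weight at least $F-C_1$ lies in $z+D(\ell_{k+J})$ at time $t$.

Let $t_i$ be the times of the grid $\tau_{k+J}\mathbb Z$ in $[\frac14,\frac12]$. There are $n\asymp\tau_k/\tau_{k+J}$ of them. Call $t_i$ *clean* if, at time $t_i$, some disc of radius $\ell_{k+J}$ with rational centre in $D(\rho_1)$ has only one colour.

**Step 3: some $t_i$ is clean with $\mathbb Q$-probability at least $\frac12$.** Steer through the first such disc. Let
$$\Gamma(t)=F-\min(G_t^a,G_t^b).$$
This function is nondecreasing. Both colours at time $s$ can join the geodesic at time $t_i$ at bounded cost. So $\Gamma(s)\le C_1$ for some $C_1=C_1(K)$. With this $C_1$ in Step 2, we get $\Gamma(t_i)>C_1$.

For given $\zeta$ and $\mathcal L$, the function $\Gamma$ crosses the level $C_1$ only once. So this outcome occurs for at most $K+3$ intervals $I$.

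The outcome also forces $|F^a-F^b|\le\Gamma(s)\le C_1$. This confines $\zeta$ to an interval of length $2C_1r_k$. Summing over $I$ and integrating over $\zeta$ gives the first term of (5.1).

The geodesic enters $I$ within a distance $C_K$ of the axis. Under the extra requirement we therefore have $|F^a-F^b|\le\delta$, which gives the factor $\delta$.

**Step 4: each $t_i$ is clean with $\mathbb Q$-probability below $\frac12$.** Steer through $(\frac34,0)$, using a spike with radius parameter $1$. Let $\gamma$ be a geodesic for $F$, and write $\gamma_i=\gamma(t_i)$. We now use the units of level $k+J$. Unlabelled constants do not depend on $K$ or $J$.

Fix an integer $b\gg1/b_0$. Let $R_i(y)$ be the supremum of
$$|S_{t,t'}(x,x')|-|x-y|-|x'-y|$$
over grid times $t<t'$ within $b+1$ of $t_i$, and over $x,x'$. For negative values of $S$, we only allow points in the disc $D(\rho_0)$ of Step 1.

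The variables $R_i(y)$ have exponential tails and finite range of dependence in $i$. There are $O_K(n^2)$ lattice points in the disc $D(\rho_1)$ of Step 1. Apply Hölder's inequality and sum over lattice sequences $(y_i)$ starting in that disc. With probability at least $0.999$, all such sequences satisfy
$$\sum_iR_i(y_i)_+\le Cn+\tfrac1{100}\sum_i|y_{i+1}-y_i|^2.$$
Treating the positive and negative parts of $S$ separately, as in Step 1, we get the same bound under $\mathbb Q$ with probability at least $0.99$.

Along the geodesic, $\sum_i\mathcal L_{t_i,t_{i+1}}(\gamma_i,\gamma_{i+1})\ge-C_KA^J\ge-n$ for large $J$. Consequently
$$\sum_i\big(R_i(\gamma_i)_++|\gamma_{i+1}-\gamma_i|^2\big)\le Cn.$$
So, for all but $n/100$ indices $i$, both $R_i(\gamma_i)$ and the steps of $\gamma$ within time $b+1$ of $t_i$ are bounded by $C$.

Take such an $i$, and suppose that $t_i$ is not clean and that regularity holds for $t_i,t_{i+1}$. We claim that $[t_i,t_{i+1}]$ is an encounter with a fixed constant $K_0$, in the static frame at $\gamma_i$.

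For $x$ in the disc $D(\rho_0)$ of Step 1, optimality of $\gamma$ gives
$$h_{t_i}(x)\le h_{t_i}(\gamma_i)+\mathcal L_{t_i,t_{i+b}}(\gamma_i,\gamma_{i+b})-\mathcal L_{t_i,t_{i+b}}(x,\gamma_{i+b})\le h_{t_i}(\gamma_i)+C+b_0|x-\gamma_i|^2.$$
Outside that disc, the quadratic bound of Step 1 has coefficient $C_K/n\le b_0$ in the present units.

The same argument applies to $h^+_{t_{i+1}}$. Here we also use that the spike adds at most $C_K$ in the units of level $k$. This proves (a).

Both colours occur within distance $2$ of $\gamma_i$. Joining these points to $\gamma_{i-1}$ proves (b). Condition (c) holds because $\gamma$ is a geodesic.

By Step 2, the $\mathbb Q$-expected number of such indices is at least $cn\,\mathbb P(\mathcal H)$. This gives the second term of (5.1). ∎

We now choose $\delta_1\le\frac14$ with $C_{K_0}\delta_1\le\frac14\log A$. We then choose $J\ge J(K_0)$ with $C_{K_0}L_*(\delta_1)\le\frac J4\log A$.

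**Lemma 5.2.** *If $\delta_2$ is small, then for every good level $k_*$ and every $k$,*
$$N_k(K_0)\le Cr_kA^{|k-k_*|/2}.$$
*Consequently:*

1. *for any $K$ fixed before $\delta_2$, we have $N_k(K)\le C_Kr_kA^{|k-k_*|}$;*
2. *for every $K$, $N_{k_*+1}(K,\delta)/r_{k_*}\to0$ as $\delta\to0$, uniformly in $k_*$.*

*Proof.* Iterate (5.1) for the quantity $\tau_kN_k(K_0)$. By (3.3), the product of the first $n$ coefficients $e^{C_{K_0}L}$ is at most $CA^{nJ/2+|k-k_*|/4}$.

The remainder tends to zero, because $\tau_{k+nJ}N_{k+nJ}(K_0)\le Cr_kA^{-nJ}$. For small $\delta_2$, the $n$th source term is at most $Cr_k\tau_kA^{-nJ}A^{(nJ+|k-k_*|)/4}$. Summing over $n$ gives the first bound.

One more application of (5.1) gives (1). For (2), first choose $J$ in (5.1) so large that the second term is small, and then let $\delta\to0$. ∎

### 5.2. The contribution of one slab

Write a slab as $B=[-2,2]$ in its own units, and condition on the landscape outside it. For $|t|\le\frac32$, consider the noiseless optimum
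$$H^\sigma(t,y)=\sup\Big\{h_{-2}(x)-\frac{|x-y|^2}{2(2+t)}-\frac{|y-z|^2}{2(2-t)}+h_2^+(z):\ x\text{ has colour }\sigma,\ z\in\mathbb R^2\Big\}.$$
The value $\Phi=\sup_{y,\sigma}H^\sigma(t,y)$ does not depend on $t$. Define the *deficits* $\Delta^\sigma=\Phi-H^\sigma$. For a unit lattice square $q$, put
$$\Delta^\sigma(q)=\inf_{y\in q}\Delta^\sigma(0,y),\qquad\Delta(q)=\min_\sigma\Delta^\sigma(q),\qquad\Delta^*(q)=\max_\sigma\Delta^\sigma(q).$$

For a small absolute constant $c_1$, let
$$X_B=\sum_qe^{-c_1\Delta(q)}\ge1,\qquad X^*_B=\sum_qe^{-c_1\Delta^*(q)}.$$
Write $\widehat X_B$ and $\widehat X_B^*$ for the same sums with $2c_1$ in place of $c_1$. We call $B$ *$K$-tame* if $X_B\le K$ and $\min_q\Delta^*(q)\le K$.

**Lemma 5.3.** *Each square $q$ has a frame in which $q$ lies within $C(1+\Delta(q))^{1/2}$ of $0$, and in which the following hold with absolute constants. For $|t|,|t'|\le\frac32$,*
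$$\Delta^\sigma(t',y')\le C\big(1+\Delta(q)+\Delta^\sigma(t,y)+|y|^2+|y'|^2\big).\tag{5.2}$$
*A path with colour $\sigma$ at time $-2$ and with $\gamma(0)\in q$ has weight at most*
$$\Phi-c\Delta^\sigma(q)-c\sup_B|\gamma|^2+C\mathcal K_q.\tag{5.3}$$
*For fixed $|t|\le\frac32$,*
$$h_t(y)\le h_{-2}(0)+C\big(\Delta(q)+\mathcal K_q+|y|^2\big).\tag{5.4}$$
*Paths of colour $\sigma$ at time $-2$ reach $(t,y)$ with weight at least $h_{-2}(0)-C(\Delta^\sigma(q)+\mathcal K_q+|y|^2)$. The analogous bounds hold for $h^+_t$.*

*Here $\mathcal K_q$ is a sum of boundedly many variables $\mathcal K$ in this frame. The bound (5.3) remains true if $S$ is replaced by $0$ on a fixed subinterval of $[-1,1]$.*

*Proof.* Take a triple $(x_0,y_0,z_0)$ that attains $\Delta(q)$ up to $1$. Use the line from $x_0$ to $z_0$ as the axis. Straightening the triple increases its value, and the result is at most $\Phi$. So $|y_0|^2\le2(\Delta(q)+1)$ and $h_{-2}(0)+h_2^+(0)\ge\Phi-\Delta(q)-1$.

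Every straight line has value at most $\Phi$. Hence
$$h_{-2}(x)\le h_{-2}(0)+\Delta(q)+1+|x|^2/8,$$
and likewise for $h_2^+$. It follows that a triple $(x,y,z)$, with $y$ at a time $|t|\le\frac32$, has value at most
$$\Phi+C(1+\Delta(q)+|y|^2)-c(|x|^2+|z|^2).\tag{5.5}$$
This bounds the endpoints of nearly optimal triples. Moving the middle point then gives (5.2).

For $y\in q$ and $x$ of colour $\sigma$, the value is also at most $\Phi-\Delta^\sigma(q)$. Take a convex combination of this bound and (5.5), and apply (3.2) on each time piece. This gives (5.3). The remaining bounds follow in the same way, using straight segments for the lower bounds. ∎

In particular, for a small absolute $c$,
$$\mathbb E_Be^{c(\Phi-F)}\le C,\qquad\mathbb E_B(F-\Phi-s)_+\le CX_Be^{-cs}.\tag{5.6}$$

**Lemma 5.4.** *For a slab of level $k$, we have $|\Omega_B|\le Cv_k\widehat X_B^*$.*

*Proof.* The open sets $U^a=\{\Delta^a<\Delta^b\}$ and $U^b=\{\Delta^b<\Delta^a\}$ in $[-1,1]\times\mathbb R^2$ are disjoint. Call a path of colour $\sigma$ at time $-2$ *safe* if its closed unit neighbourhood during $[-1,1]$ lies in $U^\sigma$.

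For an unsafe path with $\gamma(0)\in q$, two applications of (5.2) give
$$\Delta^*(q)\le C\big(1+\Delta^\sigma(q)+\sup|\gamma|^2\big).$$
By (5.3), the best weight $F_{\rm un}$ of an unsafe path therefore satisfies
$$\mathbb E_Be^{c(F_{\rm un}-\Phi)}\le\Xi:=C\sum_qe^{-c'\Delta^*(q)}.$$

Let $|u|\le1$. Shear the safe $a$-paths by $uf_B$ and leave the safe $b$-paths unchanged. By (L2), this preserves the joint law of their best weights. The sheared version of $F_{\rm un}$ has the same law as $F_{\rm un}$.

Compare each maximum in (4.3) with the maximum of the two safe weights and a floor $z$. This gives
$$u\cdot\Omega_B\le|u|^2+2\,\mathbb E_B(F_{\rm un}-z)_++\mathbb E_B(z-F)_+\le|u|^2+C\Xi e^{c(\Phi-z)}+Ce^{c(z-\Phi)}.$$
Optimising over $z$ and $u$ yields $|\Omega_B|\le C\max(\Xi^{1/4},\Xi^{1/2})$. This is at most $C\widehat X_B^*$ when $c_1\le c'/8$. ∎

### 5.3. Summing over slabs

Let $W_k=\sum_B\int\mathbb E[X_B^*X_B]\,d\zeta$. Lemma 5.4 gives $T_k\le Cv_kW_k$. We have $W_{k_0}<\infty$, because the bounds at level $0$ give $\Delta(q)\ge c|q|^2-C\mathcal K$ and $\Delta^*(q)\ge c(|\zeta|+|q|^2)-C\mathcal K$.

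The *parent* of a slab $B'$ of level $k+1$ is the slab $B$ of level $k$ with the nearest centre.

**Lemma 5.5.** *We have $\mathbb E_B[X^*_{B'}X_{B'}]\le e^{CL_k}X_B^*X_B$. Given $\varepsilon$ and $L$, there is $K$ such that the factor $e^{CL_k}$ can be replaced by $\varepsilon$ whenever $L_k\le L$ and $B$ is not $K$-tame.*

*Proof.* We use the units of $B$, and primes for $B'$. The quantities $\Phi'$ and $H'^\sigma$ are weights of paths for which $S$ is replaced by $0$ on $B'$. A path that is optimal up to the start of $B'$ has the same colour at the start of $B$.

Fix a square $q'$ of $B'$. For each colour $\sigma$, take a nearly optimal path through $q'$, and let $q_\sigma$ be its square at time $0$. Apply (5.3) to both paths, and compare the two colours at $q'$ using (5.2). Let $q$ be whichever $q_\sigma$ has the larger $\mathcal K_{q_\sigma}$. We obtain
$$\Phi-\min_\sigma\sup_{q'}H'^\sigma\ge c\big(\Delta^*(q)+d(q',q)^2\big)-C\mathcal K_q,$$
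where $d(q',q)$ is the distance from $q'$ to the axis of $q$. The same bound holds, for a suitable $q$, with $\max_\sigma$ and $\Delta(q)$.

Deficits in the units of $B'$ are nonnegative and are $A$ times larger. Put $\nu=2c_1/c$, so that $\nu\le c_1A$. Summing over $q'$ gives
$$X^*_{B'}\le e^{CL_k}e^{\nu(\Phi-\Phi')}\sum_qe^{-2c_1\Delta^*(q)+C\nu\mathcal K_q},$$
and similarly for $X_{B'}$. Since $c_1$ is small, Hölder's inequality gives
$$\mathbb E_B[X_{B'}^*X_{B'}]\le e^{CL_k}\,\widehat X_B^*\,\widehat X_B\,\big(\mathbb E_Be^{4\nu(\Phi-\Phi')}\big)^{1/2}.$$
The last expectation is bounded, by following a nearly optimal axis. This proves the first claim.

If $\min\Delta^*>K$, then $\widehat X_B^*\le e^{-c_1K}X_B^*$ and we are done. Suppose instead that $X_B>K$. Fix a large $K_1$, and let $N$ count the squares with $\Delta(q)\le K_1$.

If $N\le\sqrt K$, then $\widehat X_B\le(K^{-1/2}+e^{-c_1K_1})X_B$ and we are done again.

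Otherwise fix $M\gg K_1$. By (L4) and (3.2), each of these $N$ axes carries a gain $M$ during $[1,1+\theta_k]$ with probability at least $p=p(M,L)>0$. The gain is realised within a distance $\rho=\rho(M,L)$ of the axis.

By (5.5), each axis comes within $3\rho$ of boundedly many others during this time. So at least $N/C_{M,L}$ of these events are independent. Take the first that occurs, and follow its axis at all other times. This gives
$$\mathbb E_Be^{4\nu(\Phi-\Phi')}\le Ce^{-4\nu(M-K_1)}+C(1-p)^{N/(2C_{M,L})}.$$
The right side is small if we choose first $M$ and then $K$ large. ∎

**Proof of Proposition 4.2.** Suppose that $L_k\le L:=2L_*(\delta_1)$ and that $B$ is $K$-tame. By Lemma 5.3 and (5.6), the interval of level $k+1$ starting at $t_B$ is an encounter, with a constant $K'$, with conditional probability at least $\frac12$. For (a), note that the coefficient of $|y|^2$ in (5.4) becomes $C\tau_{k+1}/\tau_k\le b_0$.

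Each slab has at most $Ce^{L_k}$ children. Lemma 5.5 thus gives, for every $\varepsilon>0$,
$$W_{k+1}\le\varepsilon W_k+C_\varepsilon N_{k+1}(K'_\varepsilon)\quad\text{if }L_k\le L,\qquad W_{k+1}\le e^{CL_k}W_k\quad\text{in all cases}.$$

Among the $i$ levels preceding a good level, those with $L_k>L$ have $\sum L_k\le2\delta_1i\le i/2$, by (3.3). Choose $\varepsilon$ with $\varepsilon^{1/2}e^C\le A^{-3}$, and then fix $\delta_2$ as in Lemma 5.2. Iterating from level $k_0$ up to a good level $k$, we obtain
$$W_k\le CA^{-3(k-k_0)}W_{k_0}+C\sum_{i\ge0}A^{-3i}\,r_{k-i}A^i\le Cr_k.\tag{5.7}$$
Hence $T_k\le Cr_kv_k$. ∎

## 6. Proof of Proposition 4.3: lower bound via turning the geodesics

Let $k$ be a large good level. All constants in this section are uniform in $k$. By $T_k\ge c_0$, Proposition 4.2 and (4.1), we have $r_kv_k\asymp1$.

### 6.1. Two colours side by side

**Lemma 6.1.** *There are $\kappa_1,\delta,\rho>0$ and sets $\mathcal S_B\subset\mathbb R$, determined outside $B$, with*
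$$\sum_Bf_0(t_B)\,\mathbb E|\mathcal S_B|\ge\kappa_1r_k,$$
*such that the following holds for $\zeta\in\mathcal S_B$, in the units of $B$.*

*We have $X_B\le\rho$. There are a time $s\in[-\frac35,\frac12]$ and a square $q$ with $\Delta(q)\le\rho$ such that, with conditional probability at least $\kappa_1$, the function $h_s^a-h_s^b$ takes both a value $\ge\delta$ and a value $\le-\delta$ within $\rho$ of the axis of $q$.*

*Proof.* We measure sets of triples $(B',\zeta,\mathcal L)$, with $B'$ of level $k+1$, by $\sum_{B'}f_0(t_{B'})\,d\zeta\,d\mathbb P$. We have $T_{k+1}\ge c_0$ and $W_k+W_{k+1}\le Cr_k$.

By Lemma 5.4, the slabs $B'$ that are not $K$-tame contribute at most $C(e^{-c_1K}+K^{-1})$ to $T_{k+1}$. By Lemma 5.5, those whose parent is not $K$-tame also contribute little when $K$ is large. The remaining slabs have $|\Omega_{B'}|\le CKv_k$.

So the set on which $B'$ and its parent $B$ are both $K$-tame has measure at least $cr_k$. The set on which $B$ is $K$-tame has measure at most $Cr_k$, by (5.7). We may therefore discard events whose conditional probability given the outside of $B$ is small.

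After doing so, $\Phi'\ge\Phi-C$ and $\mathcal K_q\le C+\varepsilon\Delta(q)$ for all $q$, where $\varepsilon>0$ is a small constant. Let $s$ be the left endpoint of $B'$. Since $B'$ is tame, (5.3) and (5.5) show that both colours occur at time $s$ within a bounded distance of the axis of a square $q$ with $\Delta(q)\le C$.

By Lemma 5.3 and (5.6), the interval of level $k+1$ starting at $s$ is then an encounter, after we discard another small event. By Lemma 5.2(2), we may also discard the case that $|h_s^a-h_s^b|$ is uniformly very small on a very large disc.

On the remaining set, the range of $h_s^a-h_s^b$ on a bounded disc about the axis contains $[0,2\delta]$ or $[-2\delta,0]$, for some $\delta>0$. There are boundedly many choices of $s$, $q$ and the sign. So one choice has conditional probability bounded below, on a set of $(B,\zeta)$ of measure at least $cr_k$.

Finally, shift $\zeta$ by $\pm\delta$. This changes each $\Delta(q)$ by at most $2\delta$. We also use $f_0(t_{B'})=f_0(t_B)+O(\tau_k)$. ∎

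Fix $B$, the landscape outside $B$, and $\zeta\in\mathcal S_B$. We work in the units of $B$ and in the frame of $q$, with $h_{-2}(0)=0$.

We may add the bound (5.4) and equicontinuity at time $s$ to the event of Lemma 6.1. Both $h_s^\sigma$ are then equicontinuous wherever they are within $1$ of $h_s$, because their maximisers at time $-2$ are bounded.

We then fix the two points and their heights up to a small error, by the pigeonhole principle. For every $\varepsilon>0$ this gives an event $\mathcal P_0$ before time $s$, with conditional probability at least $c_\varepsilon$, on which:

- there are two small discs, of colours $a$ and $b$, centred at given points $y_a,y_b$ with $|y_\sigma|\le C$ and $|y_a-y_b|\ge c$;
- on these discs, $h_s$ is within $\varepsilon$ of given numbers $\alpha_a,\alpha_b$ with $|\alpha_\sigma|\le C$;
- $h_s(y)\le C+C_1|y|^2$, where $C_1$ is absolute.

### 6.2. Turning the pair

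We need two spikes of nearly equal height. Take two separated centres in a bounded region, and apply Lemma 3.3 at both. Let $\omega_1,\omega_2$ be the best lengths of paths confined to the two discs of radius $\ell_{k+J}$.

Given both events $\mathcal H$, these variables are independent and identically distributed. They lie in $[M,CM^2A^j]$ with probability at least $\frac12$. Hence $|\omega_1-\omega_2|\le\varepsilon$ with conditional probability at least $c\varepsilon M^{-2}A^{-j}$.

For large $j$, this probability is much larger than the conditional probability that either event $\mathcal D$ fails. By (3.4) and (L2), it is also much larger than the probability that some path avoiding both tubes violates
$$\operatorname{len}\gamma\le\varepsilon(1+|x|+|y|)-|x-y|^2/(2\theta_{k+j}).$$
So all these properties hold together with probability bounded below. We call this a *double spike*.

Let $e$ be a unit vector with $e\cdot\Omega_B=|\Omega_B|$, and let $\eta>0$ be small. **Since we are in the plane**, there is a unit vector $\mathbf n$ with
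$$|\mathbf n\cdot e|\le\eta,\qquad\mathbf n\cdot(y_a-y_b)\ge c\eta.\tag{6.1}$$
Take $x=|x|\mathbf n$ and $f$ from Proposition 4.1 at level $k+1$. Let $y'_a,y'_b$ have the same midpoint as $y_a,y_b$, with $y_a'-y_b'=x$.

Choose a point $z$, at bounded distance, such that
$$\alpha_a-\frac{|y'_a-z|^2}{2\tau_{k+1}}=\alpha_b-\frac{|y'_b-z|^2}{2\tau_{k+1}}.\tag{6.2}$$

Starting at time $s$, we arrange the following consecutive intervals:

1. a double spike of height $M$ at $y_a,y_b$;
2. a short interval of length $t_*$, on which $|S(y,y')|\le\varepsilon(1+|y|+|y'|)$;
3. a double spike of height $M$ at $y'_a,y'_b$;
4. an interval $I$ of length $\tau_{k+1}$, on which nothing is imposed;
5. a single spike of height $M'$ at $z$;
6. the rest of $B$, on which $\mathcal K\le C$.

We first choose $t_*$ small and then $M\gg1/t_*$. Next we choose $\varepsilon$ and the radii of the discs much smaller than $t_*$. Finally we choose $M'$ large. Condition 2 has probability at least $\frac12$ with some error $\varepsilon(t_*)\to0$, by (3.4), and this is the error we use there.

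Let $\mathcal P$ be the intersection of these events with $\mathcal P_0$. It is determined outside $I$, and $\mathbb P_B(\mathcal P)\ge c$. We place $f$ on $I$, which is contained in $[-\frac34,\frac34]$.

**Lemma 6.2.** *Let $t$ be the left endpoint of $I$. There is a variable $\alpha$, determined outside $I$, such that for $|u|\le1$,*
$$\max(G^{a,u}_t,G_t^b)=\alpha+\max\big(\alpha_a+\mathcal L_I^{uf}(y'_a,z),\ \alpha_b+\mathcal L_I(y_b',z)\big)+o(1).$$
*The error is arbitrarily small in $L^1(\mathbb P_B(\cdot\mid\mathcal P))$, uniformly in $u$, when the parameters are chosen as above.*

*Proof.* Consider first the weights at time $t$. Take the paths confined to the disc at $y_\sigma$ during the first double spike and to the disc at $y'_\sigma$ during the second. They have colour $\sigma$ at time $s$. Their best weight is $\alpha'+\alpha_\sigma+o(1)$. The constant $\alpha'$ is the same for both colours, because $|y_a-y_a'|=|y_b-y_b'|$.

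A path that goes from $y_a$ to $y_b'$, or from $y_b$ to $y_a'$, loses an additional $(y_a-y_b)\cdot x/(2t_*)$. This is large by (6.1). A path that is not confined to a disc during one of the double spikes loses at least $M-C/t_*$.

So every other path reaches $(t,y)$ with weight at most $\alpha'-Q+2C_1|y|^2$, where $Q$ is as large as we wish. Since $2C_1\ll1/\tau_{k+1}$, such paths are negligible among those that end near $z$. It also follows that the nearly optimal points near $y'_\sigma$ have colour $\sigma$.

Now consider the last spike. Paths confined to its disc leave $I$ near $z$. Their best continuation is a constant that is at least $h^+_2(0)+M'-C$. Paths that meet its tube and leave the disc are negligible, by Lemma 3.3(2).

Let $F^{\rm av}$ be the best weight of a path avoiding that tube. It is independent of the last event $\mathcal H$. Moreover $\mathbb P_B(\mathcal P)\ge c'\,\mathbb P(\mathcal H)$, where $c'$ does not depend on $M'$. By (5.6),
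$$\mathbb E_B\big[(F^{\rm av}-\Phi-M'/2)_+\mid\mathcal P\big]\le(C/c')\,e^{-cM'},$$
which is negligible for large $M'$. The same bound holds after shearing, which preserves the law.

Equicontinuity of $\mathcal L_I$ and $\mathcal L_I^{uf}$ completes the proof. ∎

### 6.3. Conclusion

Let
$$\Omega=\mathbb E_B\big[\mathbf 1_{\{F^a>F^b\}}V_f(\gamma^a)\mid\mathcal P\big].$$
By (6.2) and shear invariance, the pair in Lemma 6.2 has the law of the pair in (4.2), up to a common constant.

Insert Lemma 6.2 into (4.3), using the case $u=0$ for $F$. With the vector $u$ of Proposition 4.1, we get $\Omega\cdot\mathbf n\ge c$. With arbitrary unit vectors $u$, we get $|\Omega|\le C$. These two constants do not depend on $\eta$.

For small $\eta$, (6.1) therefore gives
$$\psi(\Omega)\ge c,\qquad\text{where }\psi(w)=|w|-e\cdot w.$$

Choose $k'$ so large that $f=\sum_{B'}f(t_{B'})f_{B'}$ over slabs of level $k'$, and that all the slabs occurring in this sum are contained in $I$. The function $\psi$ is nonnegative, convex and homogeneous. We have $f_B\ge\frac14\ge\frac14f$ on $I$, and $\mathcal P$ is determined outside each of these slabs. By (4.4) and Jensen's inequality,
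$$\sum_{B'}f_B(t_{B'})\,\mathbb E_B|\Omega_{B'}|-|\Omega_B|=\sum_{B'}f_B(t_{B'})\,\mathbb E_B\psi(\Omega_{B'})\ge\tfrac14\,\mathbb P_B(\mathcal P)\,\psi(\Omega)\ge c.$$

In the original units the right side is $cv_k$. For $\zeta\notin\mathcal S_B$ the left side is still nonnegative. Only finitely many time grids occur in the construction, so one $k'$ works for all $B$ and $\zeta$.

Multiply by $f_0(t_B)$, sum over $B$, and integrate. By Lemma 6.1,
$$T_{k'}-T_k\ge c\,r_kv_k\ge c'.$$
This proves Proposition 4.3, and with it Theorems 1.2 and 1.1. ∎
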